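# The lifetime of viscous point vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar Navier–Stokes flow with viscosity $\nu$ issued from $N$ point vortices in a smooth external flow. For general configurations, the approximation by Lamb–Oseen vortices was known only up to times of order $\log(1/\nu)$. We prove it up to time $\nu^{-\sigma}$, for every $\sigma<1$, as long as the vortex centers stay apart. No symmetry or stability of their motion is assumed, and separation is automatic for one vortex in an external flow and for free vortices of one sign. This time scale is optimal: a smooth external flow can destroy a vortex before any prescribed time $\nu^{-1+o(1)}$. For the free dipole we reach the full diffusive time $c/\nu$, uniformly in $\nu$.

## 1. Introduction

### 1.1 Setting

Fix nonzero circulations $\Gamma_1,\dots,\Gamma_N$ and distinct points $x_1^0,\dots,x_N^0\in\mathbb R^2$. Let $f$ be a divergence-free field on $\mathbb R^2\times[0,\infty)$, bounded with all its derivatives. For $0<\nu\le1$ consider

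$$\partial_t\omega+(u+f)\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad \omega(0)=\sum_i\Gamma_i\delta_{x_i^0},\tag{1.1}$$

where $K(x)=x^\perp/(2\pi|x|^2)$. The turnover time is of order $1$ and the diffusive time is of order $1/\nu$.

We write $\omega=\sum\Gamma_i\rho_i$, where $\rho_i$ solves the same advection–diffusion equation with datum $\delta_{x_i^0}$. For $t>0$ each $\rho_i$ is a smooth probability density. It obeys Nash's bound $\rho_i\le C/(\nu t)$ and Gaussian upper bounds with $\nu$-dependent constants [CL]. Such solutions are obtained by regularizing the data. For $f=0$ the solution is unique [GG].

Set

$$\varepsilon=\sqrt{\nu t},\qquad G(\xi)=\frac{e^{-|\xi|^2/4}}{4\pi},\qquad G_\varepsilon=\varepsilon^{-2}G(\cdot/\varepsilon),\qquad Z_i(t)=\int x\,\rho_i\,dx .$$

The question is how long $\omega$ stays close to $\sum\Gamma_iG_\varepsilon(\cdot-Z_i)$.

### 1.2 Known results

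Gallay [Ga] proved the approximation, with $L^1$ error $O(\nu t)$, on fixed time intervals when $f=0$. Donati and Gallay [DnG] treated one vortex in an external flow, including the deformation of its core. They note that their proof extends to $t\le c\log(1/\nu)$, a time they expect to be optimal in general. Ceci and Seis [CS] proved concentration for more general data, also up to logarithmic times.

Longer times were known only for special motions. Every $\nu^{-\sigma}$, $\sigma<1$, was reached by Dolce and Gallay for the dipole [DlG], by Zhang and Zhang for general pairs [ZZ], and by Dolce and Donati for polygonal crystals [DD]. Self-similar triangles are treated in [DT, Ng]. For the Euler equations, Meyer [Me] confines nearly radial vortices of size $\varepsilon$, in general position, up to times of about $\varepsilon^{-1}$.

Dolce and Gallay [DlG, §1] ask whether, for general separated configurations, the approximation lasts as long as $\nu t\ll1$. The endpoint $\sigma=1$ was open even for the dipole [DD, §1.2].

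### 1.3 New results

Let $f_i=f+\sum_{j\ne i}\Gamma_jK(\cdot-Z_j)$ be the field felt by vortex $i$. Let

$$\Lambda w=(K*G)\cdot\nabla w+(K*w)\cdot\nabla G .$$

For a traceless matrix $M$, let $W[M]$ be the solution of $\Lambda W=-(M\xi)\cdot\nabla G$ given by Lemma 6. It is the elliptic deformation of [Ga, DnG].

**Theorem 1.** *Let $0<\sigma<1$ and $d>0$. There are $C,\nu_0>0$, depending only on $\sigma$, $d$, the circulations and the bounds on $f$, with the following property. Suppose that $\nu\le\nu_0$, $T\le\nu^{-\sigma}$ and*

$$|Z_i(t)-Z_j(t)|\ge d\qquad(i\ne j,\ 0\le t\le T).\tag{1.2}$$

*Then for $\nu^3\le t\le T$,*

$$\int\langle\xi\rangle\,\Big|\varepsilon^2\rho_i(Z_i+\varepsilon\xi,t)-G-\frac{\varepsilon^2}{\Gamma_i}W[Df_i(Z_i,t)]\Big|\,d\xi\le C\varepsilon^2(\varepsilon+\nu),\tag{1.3}$$

$$\big|Z_i'-f_i(Z_i,t)-\nu t\,\Delta f(Z_i,t)\big|\le C\varepsilon^4.\tag{1.4}$$

*In particular, $\|\omega-\sum\Gamma_iG_\varepsilon(\cdot-Z_i)\|_{L^1}\le C\nu t$.*

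For $N=1$, condition (1.2) is empty. We do not claim that $Z$ stays near one fixed orbit of the point vortex system, which cannot be expected for unstable orbits. The theorem shows that such instabilities do not affect the cores.

**Corollary 2.** *Let $f=0$ and $\mathcal H(Z)=-\frac1{4\pi}\sum_{i\ne j}\Gamma_i\Gamma_j\log|Z_i-Z_j|$. In Theorem 1,*

$$|\mathcal H(Z(t))-\mathcal H(x^0)|\le C\nu(1+t).$$

*If all circulations have the same sign, or if $N=2$, then (1.2) holds automatically for $T=\nu^{-\sigma}$ and small $\nu$, with $d$ depending only on the initial data.*

The time scale in Theorem 1 cannot be improved.

**Theorem 3.** *There is an absolute constant $c_*>0$ with the following property. Let $T_\nu\le1/\nu$ satisfy $T_\nu=\nu^{-1+o(1)}$. Then there are a divergence-free $f$, bounded with all its derivatives, viscosities $\nu_n\to0$ and times $t_n\le T_{\nu_n}$ such that the corresponding solutions with datum $\delta_0$ satisfy*

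$$\sup_{x_*}\int_{|x-x_*|<1}\omega(x,t_n)\,dx\le1-c_* .$$

If $\nu T_\nu\to0$, a Lamb–Oseen vortex would still be concentrated at a point at these times. Without forcing, we can reach the endpoint for the dipole. Write $\bar x=(-x_1,x_2)$.

**Theorem 4.** *Let $f=0$ and $\omega(0)=\delta_{(1,0)}-\delta_{(-1,0)}$. There are absolute constants $C,\varepsilon_0>0$ such that, for every $\nu\le1$ and $0<t\le\varepsilon_0^2/\nu$, some $q\in\mathbb R^2$ satisfies*

$$|q_1-1|+\|\omega(t)-G_\varepsilon(\cdot-q)+G_\varepsilon(\cdot-\bar q)\|_{L^1}\le C\varepsilon\sqrt{\log(1/\varepsilon)} .$$

The endpoint for other free configurations remains open. We also do not treat ill-prepared data.

### 1.4 Idea of the proof of Theorem 1

Earlier long-time proofs use Arnold's energy [GS]. It is almost conserved only when the strain is steady in some moving frame. We use instead the *wave action* of the perturbation, which is an adiabatic invariant. The core rotates with frequency $\varepsilon^{-2}$ while the strain varies with frequency $1$, so a corrected action is conserved to any order in $\varepsilon$.

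The action controls only a negative Sobolev norm. This suffices because our approximate solution is accurate to a very high power of $\nu$. It is built along a time mollification of the *true* centers, which removes the instabilities of the point vortex system from the problem.

The expansion follows ideas of [Ga, DlG]. The decoupling in Section 5 is a version of the superadiabatic method of quantum mechanics [Ne].

## 2. A priori bounds

**Lemma 5.** *For $\varepsilon\le1$,*

$$\|\nabla^k\rho_i\|_\infty\le C_k\nu^{-k}\varepsilon^{-2-k},\qquad\int\frac{\rho_i(y)}{|x-y|}dy\le\frac C\varepsilon,\qquad\int|x-x_i^0|^2\rho_i\le\frac{C\varepsilon^2}{\nu^2}.\tag{2.1}$$

*If the points $x^0_i$ are $d$-separated and $\varepsilon\le\nu^3$, then*

$$\int\langle\xi\rangle\,|\varepsilon^2\rho_i(x_i^0+\varepsilon\xi)-G|\,d\xi\le C(\varepsilon\nu^{-3})^{1/4}.\tag{2.2}$$

*Proof.* The second bound in (2.1) follows from Nash's bound by splitting at $|x-y|=\varepsilon$. Thus $|u+f|\le C/\varepsilon$. Near time $t$, measure length in units of $\nu\varepsilon$ and time in units of $\nu^2t$. The viscosity becomes $1$, and both $\varepsilon^2\rho_i$ and the drift are bounded. Interior parabolic regularity, iterated with the Biot–Savart law, gives the first bound.

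The moment $I_i=\int|x-x_i^0|^2\rho_i$ satisfies $I_i'\le4\nu+C\varepsilon^{-1}I_i^{1/2}$, which gives the third bound.

By antisymmetry, the self-induced velocity does not contribute to $I_i'$. For $j\ne i$ we have $d\le|x-x_i^0|+|x-y|+|y-x_j^0|$, and so

$$\frac{|x-x_i^0|}{|x-y|}\le C|x-x_i^0|+C\,\frac{|x-x_i^0|^2+|y-x_j^0|^2}{|x-y|}.$$

Integrating against $\rho_i(x)\rho_j(y)$ and using (2.1) gives $I_i'\le4\nu+C\varepsilon\nu^{-2}$. Hence $I_i/\varepsilon^2\le4+C\varepsilon\nu^{-3}$.

The entropy $S=-\int\rho_i\log\rho_i$ satisfies $S'=\nu\int|\nabla\rho_i|^2/\rho_i\ge4\pi e\nu e^{-S}$, by Stam's form of the logarithmic Sobolev inequality. So $S\ge\log(4\pi e\nu t)$, the entropy of $G_\varepsilon$. The relative entropy of $\rho_i$ with respect to $G_\varepsilon(\cdot-x_i^0)$ is therefore at most $C\varepsilon\nu^{-3}$ (compare [GW]). The Pinsker and Cauchy–Schwarz inequalities give (2.2). ∎

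## 3. The approximate solution

Sections 3–6 use the hypotheses of Theorem 1.

### 3.1 Scales and moving frames

Put

$$\kappa=\nu^{(1-\sigma)/4},\qquad R=\log(1/\nu),\qquad\beta=\kappa^L,\qquad\tau=\log t,\qquad s=\kappa\tau/\nu .$$

Then $\varepsilon\le\kappa^2$, $\nu\le\kappa^4$ and $\varepsilon^2\partial_t=\nu\partial_\tau=\kappa\partial_s$. The interval $0<t\le T$ becomes $-\infty<s\le S$.

We fix the integer $L$ so large that

$$\beta\le\nu^{20},\qquad\beta^{1/10}\le\nu^{C_0},\tag{3.1}$$

where $C_0$ is an absolute constant appearing in Section 4.2. Other constants may depend on $L$, and $\nu_0$ is chosen last. A quantity is *negligible* if it is $O(\nu^k)$ for every $k$. An example is $\nu^{-C}e^{-cR^2}$.

Fix $\phi\in C_c^\infty(0,1)$ with $\int\phi=1$ and vanishing moments of orders $1,\dots,L$. Define $z_i=\phi*Z_i$, with convolution in $s$. This uses only the past. By (2.1), $|\partial_sZ_i|\le C\varepsilon/\kappa$, so

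$$|z_i-Z_i|+|\partial_s^jz_i|\le C_j\varepsilon/\kappa\quad(j\ge1).\tag{3.2}$$

In particular the $z_i$ are $d/2$-separated. Set $a_{ij}=(z_i-z_j)/\varepsilon$ and $\Omega_i(\xi,s)=\varepsilon^2\rho_i(z_i+\varepsilon\xi,t)$.

For any family $\Omega$ of profiles of unit mass, define

$$E_i[\Omega]=\varepsilon f(z_i+\varepsilon\xi,t)+\sum_{j\ne i}\Gamma_j(K*\Omega_j)(\xi+a_{ij}),\qquad c_i[\Omega]=\int E_i[\Omega]\,\Omega_i,$$

$$\mathcal R_i[\Omega]=\kappa\partial_s\Omega_i+\big(\Gamma_iK*\Omega_i+E_i[\Omega]-c_i[\Omega]\big)\cdot\nabla\Omega_i-\nu\mathcal L\Omega_i,$$

where $\mathcal L=\Delta+\frac12\xi\cdot\nabla+1$. The true solution satisfies

$$\kappa\partial_s\Omega_i+\big(\Gamma_iK*\Omega_i+E_i[\Omega]-\kappa\varepsilon^{-1}\partial_sz_i\big)\cdot\nabla\Omega_i=\nu\mathcal L\Omega_i,\qquad\kappa\partial_sZ_i=\varepsilon c_i[\Omega].\tag{3.3}$$

### 3.2 Slowly varying functions

For an integer $m\ge1$ put $\mu_0=1$ and $\mu_j=\kappa^{\min(j,m)-2}(\varepsilon+\nu)$ for $j\ge1$. For $m=0$ put $\mu_j=1$. Then

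$$\mu_{j+1}\le\mu_j\le2\kappa^{\min(j,m)},\qquad\mu_j\mu_k\le2\mu_{j+k}.$$

For a nondecreasing function $\gamma(s)$, write $a=\mathcal O_m(\gamma)$ if for all $j,\alpha$ there is $C$ with

$$|\partial_s^j\partial_\xi^\alpha a|\le C\gamma\,\mu_j\langle\xi\rangle^C .$$

We say that $(H_m)$ holds on a half-line $s\le S_*$ if $|\partial_s^jz_i|\le C_j\mu_j$ there for all $j\ge1$. By (3.2), $(H_0)$ and $(H_1)$ always hold.

Assume $(H_m)$ and drop the index $m$. The classes $\mathcal O$ are stable under products and derivatives. The chain rule gives the following three facts.

1. Let $X-\mathrm{id}=\mathcal O(\gamma')$ be supported in the ball $B_{3R}$, with $\gamma'\le\varepsilon^2$. If $a=G\mathcal O(\gamma)$, then $a\circ X^{\pm1}-a=G\mathcal O(\gamma\gamma')$. Here we use $\varepsilon^2R^C\ll1$.

2. If all $\Omega_j=G\mathcal O(1)$, then $E_i[\Omega]$ and $c_i[\Omega]$ are $\mathcal O(\varepsilon)$, and their difference is $\mathcal O(\varepsilon^2)$. Indeed, $\nabla^k(K*\Omega_j)$ decays like $\langle\xi\rangle^{-1-k}$, and $\langle\xi+a_{ij}\rangle^{-1}\le C\langle\xi\rangle/|a_{ij}|$. Also $|\partial_s^ka_{ij}|\le C\mu_k|a_{ij}|$ and $|\partial_s^kt|\le\mu_k$ for $k\ge1$.

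3. If $\Omega,\Omega'=G(1+\mathcal O(\varepsilon^2))$ and $\Omega'-\Omega=G\mathcal O(\gamma)$, then

$$\mathcal R_i[\Omega']-\mathcal R_i[\Omega]=(\Gamma_i\Lambda+\kappa\partial_s)(\Omega_i'-\Omega_i)+G\mathcal O((\varepsilon+\nu)\gamma).\tag{3.4}$$

### 3.3 The operator $\Lambda$

Use polar coordinates $(r,\theta)$, and let $\pi_n$ be the projection on the mode $e^{in\theta}$. Put

$$g=G/2,\qquad v=\frac{1-e^{-r^2/4}}{2\pi r^2},\qquad\Delta^{-1}=\frac1{2\pi}\log|\cdot|\,* .$$

Then $\nabla G=-g\xi$, $K*G=v\xi^\perp$ and $\Lambda w=\partial_\theta(vw+g\Delta^{-1}w)$. If $\pi_0F=0$, set

$$\partial_\theta^{-1}F=\frac1{2\pi}\int_0^{2\pi}\alpha F(r,\theta+\alpha)\,d\alpha .$$

Both $\pi_0$ and $\partial_\theta^{-1}$ preserve the classes $\mathcal O$. The next lemma is essentially contained in [GS] and [Ga].

**Lemma 6.** *(a) The operator $Q=v+\sqrt g\,\Delta^{-1}\sqrt g$ annihilates $\xi_1\sqrt g$ and $\xi_2\sqrt g$. If $h\in L^2$ is orthogonal to these functions and $\pi_0h=0$, then $\langle Qh,h\rangle\ge c\int v|h|^2$.*

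*(b) If $F=G\mathcal O(\gamma)$, $\pi_0F=0$ and $\int\xi F=0$, then $\Lambda W=F$ has a unique solution with the same three properties.*

*Proof.* The first claim is the identity $\Delta^{-1}(\xi_kg)=-v\xi_k$. With $y=\sqrt v\,h$ we have $\langle Qh,h\rangle=\langle(1-\mathcal T)y,y\rangle$, where $\mathcal T=-\sqrt{g/v}\,\Delta^{-1}\sqrt{g/v}$ is compact and self-adjoint.

On the mode $n\ne0$, $-\Delta^{-1}$ has the positive kernel $\frac1{2|n|}(r_</r_>)^{|n|}$. For $|n|=1$, $\mathcal T$ has the positive eigenfunction $r\sqrt{gv}$ with eigenvalue $1$. By Perron–Frobenius, this is the top eigenvalue and it is simple. Comparing kernels gives $\|\mathcal T\pi_n\|\le1/|n|$.

Thus $1-\mathcal T\ge0$ on $\ker\pi_0$, with kernel spanned by the $\xi_k\sqrt{gv}$. The constraint in (a) excludes this kernel, so compactness gives (a).

For (b), solve $(1-\mathcal T)y=(gv)^{-1/2}\partial_\theta^{-1}F$. The right side is orthogonal to the kernel. Put $W=\sqrt{g/v}\,y$. The function $\psi=\Delta^{-1}W$ is bounded by $C\gamma$, and

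$$\Delta\psi=W=v^{-1}(\partial_\theta^{-1}F-g\psi).$$

Interior elliptic regularity bounds all derivatives of $\psi$, and the same formula then gives the bounds on $W$. The construction commutes with $\partial_s$. Adding multiples of $\xi_kg$ fixes the first moments. ∎

### 3.4 Construction

**Proposition 7.** *There are radial functions $P_i$ of unit mass, and area-preserving diffeomorphisms $X_i$ equal to the identity outside $B_{3R}$, with the following properties. They do not depend on $m$. On any half-line where $(H_m)$ holds, $\Omega_i^a=P_i\circ X_i^{-1}$ satisfies*

$$X_i-\mathrm{id}=\mathcal O(\varepsilon^2),\qquad P_i-G=G\mathcal O(\varepsilon^4),\qquad\partial_\tau P_i=G\mathcal O(\varepsilon^2),\tag{3.5}$$

$$\mathcal R_i[\Omega^a]\circ X_i=G\mathcal O(\varepsilon^2\beta^2)\ \text{ on }B_{2R},\qquad\int\xi\,\Omega_i^a=\mathcal O(\beta^2).\tag{3.6}$$

*Moreover, (1.3) holds with $\Omega_i^a$ in place of the true profile and $z$ in place of $Z$.*

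*Proof.* Given $X_i$, put $\mathcal L_i\Theta=(\mathcal L(\Theta\circ X_i^{-1}))\circ X_i$. If $X_i-\mathrm{id}=\mathcal O(\varepsilon^2)$, then $\mathcal L_i-\mathcal L$ is a second order operator with coefficients $\mathcal O(\varepsilon^2)$ supported in $B_{3R}$. By the chain rule,

$$\mathcal R_i[\Omega^a]\circ X_i=\nu(\partial_\tau P_i-\mathcal L_iP_i)+\mathbf V_i\cdot\nabla P_i,\tag{3.7}$$

where

$$\mathbf V_i=(DX_i)^{-1}\Big[\big(\Gamma_iK*\Omega^a_i+E_i[\Omega^a]-c_i[\Omega^a]\big)\circ X_i-\kappa\partial_sX_i\Big].$$

This field is divergence-free because $X_i$ preserves area. Hence $\pi_0(\mathbf V_i\cdot\nabla P_i)=0$, and the radial part of (3.7) is $\nu\mathcal D_i$, where

$$\mathcal D_i=\partial_\tau P_i-\pi_0\mathcal L_iP_i .$$

Let $\zeta_1$ be a radial cutoff, equal to $1$ on $B_{2R}$ and supported in $B_{3R}$. Start from $X_i=\mathrm{id}$, $P_i=G$. At stage $k$, with $\gamma=\varepsilon^2\kappa^k$, we assume the first two bounds of (3.5) together with

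$$\mathcal R_i[\Omega^a]\circ X_i=F_i-\Gamma_i(1-\zeta_1)v\,\partial_\theta\bar W_i,\qquad\bar W_i=G\mathcal O(\varepsilon^2),$$

$$F_i=G\mathcal O(\gamma),\qquad\mathcal D_i=G\mathcal O(\varepsilon^2\gamma),\qquad\int\xi\,\Omega_i^a=\mathcal O(\gamma).$$

For $k=0$ this holds by fact 2, with $\bar W_i=0$.

*Correction of $X_i$.* We have $\pi_0F_i=\nu\mathcal D_i$. The definition of $c_i$ gives

$$\int X_i\,(\mathcal R_i\circ X_i)=\int\xi\,\mathcal R_i=(\kappa\partial_s+\nu/2)\int\xi\,\Omega_i^a,$$

so $\int\xi F_i=\mathcal O(\kappa\gamma)$. Therefore

$$F_i^\circ=F_i-\pi_0F_i-g\,\xi\cdot\int\xi F_i$$

differs from $F_i$ by $G\mathcal O(\kappa\gamma)$ and satisfies the hypotheses of Lemma 6(b). Since $\Lambda(\xi_kg)=0$, there is $W_i=G\mathcal O(\gamma)$ with

$$\Gamma_i\Lambda W_i=-F_i^\circ,\qquad\pi_0W_i=0,\qquad\int\xi W_i=-\int\xi\,\Omega_i^a .$$

Let $\Phi_i$ be the time-one flow of $\nabla^\perp\chi_i$, where $\chi_i=-\zeta_1g^{-1}\partial_\theta^{-1}W_i$. Replace $X_i$ by $X_i\circ\Phi_i$ and $\bar W_i$ by $\bar W_i+W_i$.

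Since $\nabla^\perp\chi_i\cdot\nabla G=-\zeta_1W_i$, the profile $\Omega_i^a$ changes by $\zeta_1W_i+G\mathcal O(\varepsilon^2\gamma)$. The nonlocal part of $\Lambda((1-\zeta_1)W_i)$ is $G\mathcal O(\gamma e^{-R^2/2})$. By (3.4) and fact 1, the new $F_i$ is $G\mathcal O(\kappa\gamma)$. The new first moments are $\mathcal O(\kappa\gamma)$.

Because $\mathcal LG=0$, the function $\mathcal L_iP_i=(\mathcal L\Omega_i^a)\circ X_i$ changes by $\mathcal L(\zeta_1W_i)+G\mathcal O(\varepsilon^2\gamma)$. The first term has no radial part, so the bound on $\mathcal D_i$ persists.

*Correction of $P_i$.* Note that $\int\mathcal D_i=0$. Add to $P_i$ the function

$$\tilde P_i(\tau)=-\int_0^\infty e^{\lambda\mathcal L}\mathcal D_i(\tau-\lambda)\,d\lambda .$$

Mehler's formula

$$e^{\lambda\mathcal L}(Ga)=G\int a\big(e^{-\lambda/2}\xi+\sqrt{1-e^{-\lambda}}\,\eta\big)G(\eta)\,d\eta$$

gives decay $e^{-\lambda/2}$ in our classes when $\int Ga=0$. So $\tilde P_i=G\mathcal O(\varepsilon^2\gamma)$ is radial and has zero mass. The new $\mathcal D_i$ is $\pi_0(\mathcal L-\mathcal L_i)\tilde P_i=G\mathcal O(\varepsilon^4\gamma)$, and the other bounds persist. This completes stage $k+1$.

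Stopping at $k=2L$ gives (3.6). It also gives $\partial_\tau P_i=\mathcal D_i+\pi_0\mathcal L_iP_i=G\mathcal O(\varepsilon^2)$.

For the last claim, let $M_i$ be the matrix $Df_i$ computed at the positions $z$. At stage $0$ we have $F_i=F_i^\circ=\varepsilon^2(M_i\xi)\cdot\nabla G+G\mathcal O(\varepsilon^3)$. The first correction is therefore $W_i=\varepsilon^2\Gamma_i^{-1}W[M_i]+G\mathcal O(\varepsilon^3)$.

Since $\kappa\partial_s\mathcal O_1(\gamma)\subset\mathcal O_0((\varepsilon+\nu)\gamma)$, the bounds of stage $1$ hold in the class $\mathcal O_0$ with $\gamma=\varepsilon^2(\varepsilon+\nu)$. Running the remaining stages in that class shows that all later corrections are at most of this size. ∎

Put $g_i=-\partial_rP_i/r$. By (3.5), $g_i=g(1+\mathcal O(\varepsilon^2))$, and $\partial_\tau\log g_i=\mathcal O(\varepsilon^2)$ on $B_{2R}$. Smoothness at the origin follows from the formula $a'(r)/r=\int_0^1\lambda(\Delta a)(\lambda\xi)\,d\lambda$ for radial $a$.

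Write $\mathbf V_i=\nabla^\perp\Psi_i$, so that $\mathbf V_i\cdot\nabla P_i=g_i\partial_\theta\Psi_i$. The nonradial part of (3.7) gives $\partial_\theta\Psi_i=\mathcal O(\nu\varepsilon^2)$ on $B_{2R}$. Hence, on $B_{2R}$,

$$\mathbf V_i=v_i\,\xi^\perp+\nu\mathbf b_i,\qquad v_i=\Gamma_iv+\mathcal O(\varepsilon^2)\ \text{ radial},\qquad\mathbf b_i=\mathcal O(\varepsilon^2).\tag{3.8}$$

## 4. The bootstrap

### 4.1 Hypotheses

Put

$$\Theta_i=\Omega_i\circ X_i,\qquad w_i=\Theta_i-P_i,\qquad e_i=\kappa\varepsilon^{-1}\partial_sz_i-c_i[\Omega^a].$$

Let $k_{ij}(\xi,\eta)=\frac1{2\pi}\log|X_i(\xi)-X_j(\eta)+a_{ij}|$, with the constant $\frac1{2\pi}\log|a_{ij}|$ subtracted when $i\ne j$. Note that $k_{ij}(\xi,\eta)=k_{ji}(\eta,\xi)$. Equation (3.3) becomes

$$\kappa\partial_s\Theta_i+(\mathbf V_i+\nabla^\perp\psi_i)\cdot\nabla\Theta_i=\nu\mathcal L_i\Theta_i,\qquad\psi_i=\sum_j\Gamma_j\int k_{ij}(\cdot,\eta)w_j(\eta)\,d\eta+e_i^\perp\cdot X_i .\tag{4.1}$$

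Let $\zeta$ be a radial cutoff with values in $[0,1]$, equal to $1$ on $B_{R/2}$ and supported in $B_{3R/4}$. Let $\mathsf D=-i\partial_\theta$ and $\mathsf N=\max(1,|\mathsf D|)$. Define

$$h_i=|\Gamma_i|^{1/2}\zeta g_i^{-1/2}w_i,\qquad U=\mathsf N^{-1/2}h\in H:=L^2(B_R;\mathbb C^N).$$

Unmarked norms are those of $H$.

To control the tails, fix a smooth, concave, nondecreasing function $\mathfrak q$, with $\mathfrak q(y)=y$ for $y\le1$ and $\mathfrak q$ constant for $y\ge4$. Put

$$\varphi=\exp\big(\tfrac15R^2\mathfrak q(|\xi|^2/R^2)\big),\qquad J_i=\int\varphi\,\Theta_i .$$

Let $s_0$ be the time when $\varepsilon=e^{-R^3}$. By (2.2), for $s\le s_0$ both $|z_i-x_i^0|/\varepsilon$ and $\|w_i\|_{L^1}$ are at most $e^{-R^3/5}$. Since $w_i$ is bounded, $\|U\|$ is negligible and $J_i\le C$ for $s\le s_0$.

Assume now that, for some $S_*\in[s_0,S]$,

$$\|U\|\le\beta,\qquad J_i\le\nu^{-1}\qquad\text{for }s\le S_*.\tag{4.2}$$

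We shall improve both bounds strictly, with constants independent of $S_*$. By continuity, (4.2) then holds up to $S$. In the variable $\tau$, the interval $[s_0,S]$ has length at most $2R^3$.

### 4.2 Strong norms

By (4.2) and the moment bound in (2.1), $\int_{|\xi|>R/2}\langle\xi\rangle\Theta_i$ is negligible.

On unit balls inside $B_R$, interpolate between the $L^1$ bound given by $J_i$ and the derivative bounds (2.1), with exponent $9/10$ on the $L^1$ norm. This yields

$$|\nabla^kw_i|\le C\nu^{-n_k}e^{-|\xi|^2/6}\qquad\text{on }B_{R-1},\tag{4.3}$$

with absolute exponents $n_k$. Since $g_i^{-1/2}\le Ce^{|\xi|^2/8}$, the functions $g_i^{-1/2}\nabla^kw_i$ are negligible on $\operatorname{supp}\nabla\zeta$. Also $\|h\|_{H^k}\le C\nu^{-n_k}$.

Interpolating first in powers of $\mathsf N$ and then in Sobolev spaces gives $\|h\|_{H^1}\le C\nu^{-C_0}\beta^{9/10}$, with $C_0$ absolute. By (3.1),

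$$\|h\|_{H^1}+\sum_i\int\langle\xi\rangle|w_i|\le C\beta^{4/5}.\tag{4.4}$$

### 4.3 The centers

**Lemma 8.** *For $s\le S_*$ and all $j\ge0$,*

$$|\partial_s^je_i|\le C_j\kappa^2\beta,\qquad|Z_i-z_i|\le C\varepsilon\kappa\beta,\qquad|\langle U_i,\zeta\xi_k\sqrt g\rangle|\le C\kappa\beta .$$

*Proof.* If $|a|+|\nabla a|\le\langle\xi\rangle^C$ on $B_R$, then

$$\Big|\int a\,\zeta w_j\Big|\le C\|\mathsf N(a\sqrt{g_j})\|\,\|U\|\le C\beta.\tag{4.5}$$

In the coordinates $X_i$,

$$c_i[\Omega]=\int\varepsilon f(z_i+\varepsilon X_i,t)\,\Theta_i+\sum_{j\ne i}\Gamma_j\iint K(X_i(\xi)-X_j(\eta)+a_{ij})\,\Theta_i(\xi)\Theta_j(\eta).$$

The same formula with $P$ in place of $\Theta$ gives $c_i[\Omega^a]$. Inserting $\zeta$ in each variable costs a negligible error. On $B_R$ the kernels and their gradients are $O(\varepsilon)$. So (4.5) gives

$$|r_i|\le C\kappa^2\beta,\qquad r_i:=c_i[\Omega]-c_i[\Omega^a].\tag{4.6}$$

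Write $c_i^a=c_i[\Omega^a]$. By (3.3),

$$\kappa\partial_sz_i=\phi*(\varepsilon c_i^a)+\phi*(\varepsilon r_i).$$

If $(H_m)$ holds, then $\varepsilon c_i^a=\mathcal O_m(\varepsilon^2)$. In the last term we put all derivatives on $\phi$, and obtain

$$|\partial_s^{j+1}z_i|\le C\kappa^{-1}\varepsilon\big(\varepsilon\kappa^{\min(j,m)}+\kappa^2\beta\big).$$

For $m\le L$ this implies $(H_{m+1})$. Hence $(H_L)$ holds, and $|\partial_s^j(\varepsilon c_i^a)|\le C\varepsilon^2\beta$ for $j\ge L$. Now

$$\varepsilon e_i=\phi*(\varepsilon c_i^a)-\varepsilon c_i^a+\phi*(\varepsilon r_i).$$

Taylor's formula and the vanishing moments of $\phi$ give the first bound.

Next, $Z_i-z_i=\phi_1*\partial_sZ_i$, where $\phi_1(y)=\mathbf 1_{[0,1]}(y)\int_y^1\phi$. The moments of $\phi_1$ of orders $0,\dots,L-1$ vanish. Therefore $|Z_i-z_i|\le C\kappa^{-1}(\varepsilon^2\beta+\varepsilon\kappa^2\beta)$, which gives the second bound.

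Finally,

$$\int X_iw_i=(Z_i-z_i)/\varepsilon-\int\xi\,\Omega_i^a=O(\kappa\beta).$$

On the other hand, $\langle U_i,\zeta\xi_k\sqrt g\rangle=|\Gamma_i|^{1/2}\int\zeta^2\xi_k\sqrt{g/g_i}\,w_i$. By (3.5) and (4.5), the last integral differs from the $k$-th component of $\int X_iw_i$ by $O(\kappa\beta)$. ∎

### 4.4 The tails

Use $\|K*w\|_\infty\le C\|w\|_{L^1}^{1/2}\|w\|_\infty^{1/2}$, together with (4.4) and Lemma 8. This gives

$$\|\nabla\psi_i\|_\infty\le C\beta^{2/5}\le C\nu^8.\tag{4.7}$$

Since $0\le\mathfrak q'\le1$ and $\mathfrak q''\le0$,

$$\mathcal L^*\varphi=\Delta\varphi-\tfrac12\xi\cdot\nabla\varphi\le\mathfrak q'\big(\tfrac45-\tfrac1{25}|\xi|^2\big)\varphi\le C .$$

Test (4.1) with $\varphi$. This function is radial, is constant outside $B_{2R}$, and satisfies $|\nabla^k\varphi|\le CR^k\varphi$. By (3.8) and (4.7), $\partial_\tau J_i\le C+\kappa J_i$. Thus $J_i\le CR^3$, which improves the second bound in (4.2).

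## 5. The wave action

In this section a dot denotes $\partial_s$, and $a\lesssim b$ means $a\le CR^Cb$. Let $V=H_0^1(B_R;\mathbb C^N)$, with

$$\|U\|_V^2=\|\nabla U\|^2+\tfrac1{16}\|\xi U\|^2 .$$

The projections $\pi_n$ are orthogonal in both $H$ and $V$.

### 5.1 The equation for $U$

On $B_R$, subtracting (3.7) from (4.1) gives

$$\kappa\dot w_i+\partial_\theta(v_iw_i+g_i\psi_i)=\nu(\mathcal L_i-\mathbf b_i\cdot\nabla)w_i-\nabla^\perp\psi_i\cdot\nabla w_i-\mathcal R_i[\Omega^a]\circ X_i .$$

Let $\varsigma=\operatorname{diag}(\operatorname{sgn}\Gamma_i)$. Let $\mathcal K$ be the self-adjoint operator on $H$ with kernels

$$|\Gamma_i\Gamma_j|^{1/2}\,(\zeta\sqrt{g_i})(\xi)\,k_{ij}(\xi,\eta)\,(\zeta\sqrt{g_j})(\eta),$$

and let $\mathcal Q=\operatorname{diag}(\varsigma_iv_i)+\mathcal K$.

Multiply the equation by $|\Gamma_i|^{1/2}\zeta g_i^{-1/2}$ and apply $\mathsf N^{-1/2}$. In the linear term containing $\psi_i$, replace $w_j$ by $\zeta^2w_j$. We get

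$$\kappa\dot U+i\mathsf AU=\nu\mathsf MU+\mathsf F+\mathrm{err},\tag{5.1}$$

where

$$\mathsf A=\mathsf N^{-1/2}\mathsf D\,\mathcal Q\,\varsigma\,\mathsf N^{1/2},\qquad\mathsf F_i=-\mathsf N^{-1/2}|\Gamma_i|^{1/2}\zeta\sqrt{g_i}\,\partial_\theta(e_i^\perp\cdot X_i),$$

$$\mathsf M_i=\mathsf N^{-1/2}\big[g_i^{-1/2}(\mathcal L_i-\mathbf b_i\cdot\nabla)g_i^{1/2}-\tfrac12\partial_\tau\log g_i\big]\mathsf N^{1/2}.$$

The term $\mathrm{err}$ collects the negligible cutoff errors, the residual (3.6) and the quadratic term. By (4.4) and (4.7),

$$\|\mathrm{err}\|\le CR\beta^{6/5}\le\nu\kappa\beta.\tag{5.2}$$

Put $\Sigma=\varsigma\operatorname{sgn}\mathsf D$, with $\operatorname{sgn}0=0$. The Hamiltonian structure of the Euler equations takes the form

$$\mathsf A\Sigma=\mathsf N^{1/2}(\operatorname{sgn}\mathsf D)\,\mathcal Q\,(\operatorname{sgn}\mathsf D)\mathsf N^{1/2}\ \text{ is symmetric},\qquad\pi_0\mathsf A=0.\tag{5.3}$$

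Note also that $\pi_0\mathsf F=0$.

### 5.2 Spectral gap and size of the perturbation

Let $p$ be the orthogonal projection, in each component, on the span of $\zeta\xi_1\sqrt g$ and $\zeta\xi_2\sqrt g$. By Lemma 8, $\|pU\|_V\le C\kappa\beta$. Define

$$Q_R=v+\zeta\sqrt g\,\Delta^{-1}\zeta\sqrt g,\qquad\mathsf A_0=\operatorname{diag}(\Gamma_i)\,\mathsf D\,(1-p)Q_R(1-p),$$

$$\Pi=\mathbf 1_{\{\Sigma=1\}}(1-p),\qquad\Pi'=1-\Pi .$$

The operators $\mathsf A_0,\Pi,\Sigma,\mathsf D$ are self-adjoint, commute, and do not depend on $s$.

Since $\langle Q_Rh,h\rangle=\langle Q\zeta h,\zeta h\rangle+\int(1-\zeta^2)v|h|^2$, Lemma 6(a) gives

$$\mathsf A_0\ge\gamma_0:=cR^{-2}\ \text{ on }\operatorname{Ran}\Pi,\qquad\mathsf A_0\le0\ \text{ on }\operatorname{Ran}\Pi'.\tag{5.4}$$

For an operator $\mathsf Y$ put $\mathsf Y_{nn'}=\pi_n\mathsf Y\pi_{n'}$ and

$$\|\mathsf Y\|_\sharp=\|\mathsf Y\|_{H\to H}+\|\mathsf Y\|_{V\to V}+\|\mathsf Y^*\|_{V\to V}.$$

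Write $\mathsf Y\in\mathfrak I(\gamma)$ if $\|\partial_s^j\mathsf Y_{nn'}\|_\sharp\lesssim\gamma\langle n\rangle^{-k}\langle n'\rangle^{-k}$ for all $j,k$.

**Lemma 9.** *Let $\mathsf B=\mathsf A-\mathsf A_0$ and $\mathsf M_0=\Delta-|\xi|^2/16+1/2$. Then:*

*(a) $\|\partial_s^j\mathsf B_{nn'}\|_\sharp\lesssim\kappa^2\langle n\rangle\langle n-n'\rangle^{-k}$ for all $j,k$;*

*(b) $\Pi\mathsf B\Pi'\in\mathfrak I(\kappa^2)$;*

*(c) $\|e^{i\lambda\mathsf A_0}\pi_n\|_\sharp\lesssim\langle n\lambda\rangle^2$;*

*(d) $|\langle(\mathsf M-\mathsf M_0)U,U'\rangle|\le\kappa\|U\|_V\|U'\|_V$ for all $U,U'\in V$.*

*Proof.* If $\alpha\mapsto e^{i\alpha\mathsf D}\mathsf Ye^{-i\alpha\mathsf D}$ has $k$ bounded derivatives, then $\mathsf Y_{nn'}$ gains a factor $\langle n-n'\rangle^{-k}$. For an integral operator, this conjugation rotates both variables of the kernel together.

(a) The local part of $\mathsf B$ is $(v_i-\Gamma_iv)\mathsf D$, which is covered by (3.8). For the self-interaction, write

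$$k_{ii}-\frac1{2\pi}\log|\xi-\eta|=\frac1{2\pi}\log\Big|\int_0^1DX_i(\eta+\lambda(\xi-\eta))\,d\lambda\;\frac{\xi-\eta}{|\xi-\eta|}\Big| .$$

A joint rotation only conjugates $X_i$ by that rotation. So this function and all its $(s,\alpha)$ derivatives are $\lesssim\kappa^2$, with gradients $\lesssim\kappa^2/|\xi-\eta|$. The corresponding operators, with their cutoffs, map $H$ to $V$ with norm $\lesssim\kappa^2$. So do their adjoints.

The same holds for the error made by replacing $g_i$ with $g$. For $i\ne j$, all derivatives of $k_{ij}$ on $B_R\times B_R$ are $\lesssim\varepsilon\le\kappa^2$. By Lemma 6(a), $Q_Rp$ and $pQ_R$ are negligible as maps from $H$ to $V$. The factors involving $\mathsf N$ and $\mathsf D$ cost $\langle n\rangle^{1/2}\langle n'\rangle^{1/2}$. This proves (a).

(b) The blocks with $i\ne j$ have smooth kernels. For $i=j$, $\Pi$ selects $\varsigma_in\ge1$ and $\Pi'$ selects $\varsigma_in'\le1$. Then $|n-n'|\ge|n|+|n'|-2$, and (a) applies.

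(c) On the mode $n$, $\mathsf A_0$ equals $n\Gamma_iv$ plus an operator from $H$ to $V$ of norm $\lesssim|n|$. Multiplication by $e^{i\lambda n\Gamma_iv}$ has norm $\lesssim\langle n\lambda\rangle$ on $V$. Now use Duhamel's formula and unitarity on $H$.

(d) We have $\mathsf M_0=g^{-1/2}\mathcal Lg^{1/2}$. Before conjugation by $\mathsf N^{1/2}$, the difference $\mathsf M-\mathsf M_0$ is a second order operator with coefficients $\mathcal O(\varepsilon^2)$. Its blocks have norm $\lesssim\kappa^2\langle n-n'\rangle^{-k}$ as forms on $V$. The conjugation costs $C\langle n-n'\rangle^{1/2}$, and Schur's test concludes. ∎

### 5.3 Decoupling to high order

**Lemma 10.** *There is $\mathsf T=\Pi\mathsf T\Pi'\in\mathfrak I(\kappa^2)$ such that $\ell=\Pi+\mathsf T$ and $\mathsf A_+=\ell\mathsf A\Pi$ satisfy*

$$\kappa\dot\ell-i\ell\mathsf A+i\mathsf A_+\ell=\mathsf E,\qquad\|\mathsf E\|_{H\to H}\le\beta.\tag{5.5}$$

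*There is also $y_*(s)\in\operatorname{Ran}\Pi$ with $\|y_*\|_V\le\kappa\beta$ and $\|\kappa\dot y_*+i\mathsf A_+y_*-\ell\mathsf F\|\le\beta^2$.*

*Proof.* We invert the commutator with $\mathsf A_0$ as in [BDM]. Take a smooth function equal to $1/y$ for $|y|\ge1$, and write it as $\int\vartheta(\lambda)e^{i\lambda y}d\lambda$. All its derivatives lie in $L^2$, so $\langle\lambda\rangle^k\vartheta\in L^1$ for every $k$. For $\mathsf Y=\Pi\mathsf Y\Pi'$ set

$$\mathcal S\mathsf Y=\int\vartheta(\gamma_0\lambda)\,e^{i\lambda\mathsf A_0}\mathsf Ye^{-i\lambda\mathsf A_0}\,d\lambda .$$

By (5.4) and the spectral theorem, applied block by block, $[\mathsf A_0,\mathcal S\mathsf Y]=\mathsf Y$. By Lemma 9(c), $\mathcal S$ preserves $\mathfrak I(\gamma)$. By Lemma 9(a), multiplication by $\mathsf B$ on either side maps $\mathfrak I(\gamma)$ to $\mathfrak I(\kappa^2\gamma)$.

The left side of (5.5) equals

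$$\mathsf E(\mathsf T)=\kappa\dot{\mathsf T}+i[\mathsf A_0,\mathsf T]-i(\Pi+\mathsf T)\mathsf B(\Pi'-\mathsf T),$$

which has the form $\Pi(\cdot)\Pi'$. By Lemma 9(b), $\mathsf E(0)\in\mathfrak I(\kappa^2)$. Set $\mathsf T_0=0$ and $\mathsf T_{k+1}=\mathsf T_k+i\mathcal S\mathsf E(\mathsf T_k)$.

The commutator term of the increment cancels $\mathsf E(\mathsf T_k)$. Every other new term contains $\kappa\partial_s$ or $\mathsf B$. Hence $\mathsf E(\mathsf T_k)\in\mathfrak I(\kappa^{k+2})$, and we take $\mathsf T=\mathsf T_L$.

By Lemma 8, $\|\partial_s^j\pi_n\ell\mathsf F\|_V\lesssim\kappa^2\beta\langle n\rangle^{-k}$ for all $j,k$. Such bounds are preserved by

$$\mathsf A_0^{-1}\Pi=\int\vartheta(\gamma_0\lambda)e^{i\lambda\mathsf A_0}\Pi\,d\lambda .$$

Start from $y_*=0$ and repeatedly add $i\mathsf A_0^{-1}(\kappa\dot y_*+i\mathsf A_+y_*-\ell\mathsf F)$. Since $\mathsf A_+=\mathsf A_0\Pi+\ell\mathsf B\Pi$, each step gains a factor $\kappa$ in the residual. So $L$ steps suffice. ∎

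### 5.4 The adiabatic invariant

On $\operatorname{Ran}\Pi$ consider the self-adjoint operator

$$\mathsf C=\ell\Sigma\ell^*=\Pi+\mathsf T\Sigma\mathsf T^*.$$

It is invertible there, with $\|\mathsf C^{-1}-\Pi\|_\sharp\le\kappa$. Differentiate it using (5.5). The terms $i\ell\mathsf A\Sigma\ell^*$ and $-i\ell\Sigma\mathsf A^*\ell^*$ cancel by (5.3), which leaves

$$\kappa\dot{\mathsf C}=-i\mathsf A_+\mathsf C+i\mathsf C\mathsf A_+^*+O_{H\to H}(\beta).\tag{5.6}$$

Put $y=\ell U-y_*$ and $q=\mathsf C^{-1}y$. These functions are smooth in $\theta$, so no domain questions arise. Define

$$\mathcal W=2\langle\mathsf C^{-1}y,y\rangle+\|\pi_0U\|^2 .$$

The first term is the corrected wave action. Since $U$ is real, $2\operatorname{Re}\Pi U+\pi_0U=U-pU$. With (4.2) and Lemma 8, this gives

$$\mathcal W=\|U\|^2+O(\kappa\beta^2).\tag{5.7}$$

For the same reason, $\tilde U=2\operatorname{Re}\ell^*q+\pi_0U$ satisfies

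$$\|\tilde U-U\|_V\le C\kappa(\|U\|_V+\beta),\qquad\|\tilde U\|\le C\beta.\tag{5.8}$$

By (5.1) and Lemma 10,

$$\kappa\dot y+i\mathsf A_+y=\ell(\nu\mathsf MU+\mathrm{err})+O_H(\beta^2),\qquad\kappa\pi_0\dot U=\pi_0(\nu\mathsf MU+\mathrm{err}).$$

Now $\partial_s\langle\mathsf C^{-1}y,y\rangle=2\operatorname{Re}\langle\dot y,q\rangle-\langle\dot{\mathsf C}q,q\rangle$. By (5.6), the terms containing $\mathsf A_+$ cancel. What remains is

$$\nu\partial_\tau\mathcal W=2\langle\nu\mathsf MU+\mathrm{err},\tilde U\rangle+O(\beta^3).$$

Put $\mathfrak d=-\langle\mathsf M_0U,U\rangle=\|U\|_V^2-\frac12\|U\|^2$. It is nonnegative, because $-\Delta+|\xi|^2/16$ has lowest eigenvalue $1/2$. Also $\|U\|_V^2\le\mathfrak d+\beta^2$. Lemma 9(d), (5.2) and (5.8) give

$$\partial_\tau\mathcal W\le-2\mathfrak d+C\kappa(\mathfrak d+\beta^2)\le C\kappa\beta^2 .$$

Integrate from $s_0$, where $\|U\|$ is negligible. By (5.7), $\|U\|^2\le CR^3\kappa\beta^2\le\beta^2/4$. This improves the first bound in (4.2) and closes the bootstrap.

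## 6. Proofs of Theorem 1 and Corollary 2

**Theorem 1.** By (4.4) and Lemma 8, the true profile centered at $Z_i$ differs from $\Omega_i^a$ by $O(\beta^{4/5})$ in $L^1(\langle\xi\rangle d\xi)$. For $t\ge\nu^3$ we have $\beta^{4/5}\le\nu^{16}\le\varepsilon^4$. So (1.3) follows from Proposition 7.

By (3.3) and (4.6), up to an error $O(\beta/\varepsilon)$,

$$Z_i'=\int f(z_i+\varepsilon\xi,t)\,\Omega_i^a+\sum_{j\ne i}\Gamma_j\iint K(z_i-z_j+\varepsilon(\xi-\eta))\,\Omega_i^a(\xi)\Omega_j^a(\eta).$$

The first moments of $\Omega_i^a$ are $O(\beta^2)$. Its second and third moments equal those of $G$ up to $O(\varepsilon^2)$. The singularity of $K$ contributes $O(e^{-c/\varepsilon^2})$. Taylor expansion to third order, with $\Delta K=0$ away from the origin, gives (1.4). ∎

**Corollary 2.** The energy $\mathcal E=-\frac1{4\pi}\iint\log|x-y|\,\omega(x)\omega(y)$ satisfies $\mathcal E'=-\nu\|\omega\|_{L^2}^2$. Let

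$$\eta(t)=\sum_i\int\langle\xi\rangle\,|\varepsilon^2\rho_i(Z_i+\varepsilon\xi)-G|\,d\xi,\qquad c_G=\iint\log|\xi-\xi'|\,G(\xi)G(\xi').$$

When $\eta\le1$ and the centers are separated,

$$\mathcal E=\mathcal H(Z)-\frac1{4\pi}\sum_i\Gamma_i^2(\log\varepsilon+c_G)+O(\eta+\varepsilon^2).\tag{6.1}$$

For Gaussian profiles this is Newton's theorem. To replace the true profiles by $G$, use that they are bounded, that $\log|y|-\log\langle y\rangle\in L^1+L^\infty$, and that $\log\langle y\rangle$ is Lipschitz.

By Theorem 1, $\eta\le C\varepsilon^2$ for $t\ge\nu^3$. Hence $\nu\|\omega\|_{L^2}^2=\sum\Gamma_i^2/(8\pi t)+O(\nu)$. Integrate from $\nu^3$ and compare with (6.1): the logarithms cancel. For $t\le\nu^3$, (2.1) gives $|Z_i-x_i^0|\le C\nu$. This proves the bound on $\mathcal H$.

If $N=2$, that bound controls $|Z_1-Z_2|$ directly. If all $\Gamma_i$ have one sign, Jensen's inequality and the law of angular impulse give

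$$\sum|\Gamma_i||Z_i|^2\le\sum|\Gamma_i|\big(|x_i^0|^2+4\nu t\big).$$

All distances are then bounded above, so the bound on $\mathcal H$ bounds them below. In both cases, for small $\nu$, the lower bound depends only on the initial data. Call it $2d$. A continuity argument gives (1.2) up to $T=\nu^{-\sigma}$. ∎

## 7. Proof of Theorem 3

We apply many weak, short strain pulses, with signs chosen to drain the energy of the vortex.

Fix a small $\nu$. Suppose $f$ is already defined up to time $T_\nu/2$, with $\|f\|_{C^2}\le1$. Put

$$Y=\frac{\log(1/\nu)}{\nu T_\nu}=\nu^{-o(1)},\qquad\theta=Y^{-4},\qquad\lambda_0=\nu^{1/4},$$

$$F=\frac1{4\pi}\iint\log|x-y|\,\omega(x)\omega(y).$$

For any continuation of $f$ with the same bound, (2.1) and the logarithmic estimate for $\nabla u$ give, on $[T_\nu/2,T_\nu]$,

$$\|\omega\|_{L^2}+\|u\|_{W^{1,\infty}}\le CY,\qquad|F|\le C\log(1/\nu).\tag{7.1}$$

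**Choice of the strain.** Suppose that at a time $t_0$ in this interval, a unit ball $B$ with center $x_*$ carries mass greater than $1-c_*$. Write $\omega_0,u_0$ for the solution at that time.

Let $S_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix}$ and $S_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. Let $V_1,V_2$ be translates of two fixed smooth, compactly supported, divergence-free fields, with $V_k=S_k(x-x_*)$ on $B$.

Under pure transport by $V_k$, the first derivative of $F$ is $Q(u)=\int u\cdot\mathsf Su$, where $\mathsf S$ is the symmetric gradient of $V_k$. The second derivative at $\omega_0$ has two expressions:

$$Q_k''=-2\langle\omega_0V_k^\perp,\Xi\rangle=\frac1{4\pi}\iint\big(V_k(x)\cdot\nabla_x+V_k(y)\cdot\nabla_y\big)^2\log|x-y|\;\omega_0(x)\omega_0(y).$$

Here $\Xi=\mathbb P(\mathsf Su_0)$, and $\mathbb P$ is the Leray projection.

The last kernel is bounded by an absolute constant. On $B\times B$ it equals $2-2(e\cdot S_ke)^2$, where $e=(x-y)/|x-y|$. Its sum over $k=1,2$ is therefore $2$ on $B\times B$. If $c_*$ is small enough, some $k$ has $Q_k''\ge1/(8\pi)$. Fix that $k$.

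**Choice of the sign.** Let $\lambda(t)$ increase from $0$ to $\lambda_0$ on $[t_0,t_0+\theta]$, as a rescaling of a fixed smooth function that is constant near both endpoints. Let $\omega_\pm,u_\pm$ be the solutions with $f=\pm\lambda'(t)V_k$. They satisfy

$$\partial_tu_\pm+\mathbb P\big(\omega_\pm(u_\pm\pm\lambda'V_k)^\perp\big)=\nu\Delta u_\pm .$$

The difference $\delta=u_+-u_-$ solves

$$\partial_t\delta+\mathbb P(u_+\cdot\nabla\delta+\delta\cdot\nabla u_-)+\lambda'\,\mathbb P\big((\omega_++\omega_-)V_k^\perp\big)=\nu\Delta\delta.\tag{7.2}$$

Energy estimates, with (7.1), $\theta Y\le1$ and $\nu\le\theta$, give

$$\|\delta\|_{L^2}\le CY\lambda_0,\qquad\|u_\pm-u_0\|_{L^2}\le C\theta Y^2 .$$

Test (7.2) with $\Xi$, which satisfies $\|\Xi\|_{H^1}\le CY$. Since $\omega_\pm-\omega_0=\operatorname{curl}(u_\pm-u_0)$, we find

$$\langle\delta,\Xi\rangle=\lambda Q_k''+O(\lambda_0\theta Y^3).$$

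Consequently,

$$Q(u_+)-Q(u_-)=\int\delta\cdot\mathsf S(u_++u_-)=2\lambda Q_k''+O(\lambda_0/Y).$$

Now $F_\pm'=\nu\|\omega_\pm\|_{L^2}^2\pm\lambda'Q(u_\pm)$. The two increments of $F$ therefore sum to at least $\lambda_0^2(Q_k''-C/Y)$. For one of the signs, $F$ increases by at least $\lambda_0^2/(32\pi)$. We choose that sign.

**Iteration.** Start at $T_\nu/2$ and repeat as long as some unit ball carries mass greater than $1-c_*$. If this could go on until time $T_\nu-\theta$, then $F$ would increase by at least $c\nu^{1/2}T_\nu\ge\nu^{-1/4}$. That contradicts (7.1). So the process stops at some time before $T_\nu$, and there the conclusion holds.

The pulses have $C^j$ norm at most $C_j\lambda_0\theta^{-j-1}$, which tends to $0$ with $\nu$ for each $j$. Choose $\nu_n\to0$ so fast that the intervals $[T_{\nu_n}/2,T_{\nu_n}]$ are disjoint and increasing. Carry out the construction on each in turn, and set $f=0$ elsewhere. ∎

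## 8. Proof of Theorem 4

We combine the energy–impulse principle for vortex pairs [BLL] with parabolic symmetrization.

By uniqueness, $\omega$ is odd in $x_1$. By the maximum principle it is nonnegative for $x_1>0$. Put $\varrho=\omega\mathbf 1_{x_1>0}$. Then $0\le\varrho\le\rho_1$, and conservation of impulse gives $\int x_1\varrho=1$.

We use the comparison theorem of [ALT], in the form applied in [GGL]: a probability density transported by a divergence-free drift, with diffusivity $\nu$, is at time $t$ less concentrated than $G_\varepsilon$. That is, its integral over any set is at most the integral of $G_\varepsilon$ over the centered disk of the same area.

It follows that

$$\int\Phi(\varrho)\le\int\Phi(G_\varepsilon)\tag{8.1}$$

for every convex nondecreasing $\Phi$ with $\Phi(0)=0$. Let $\Omega=\varepsilon^2\varrho(\varepsilon\,\cdot)$. Riesz's rearrangement inequality and the same comparison give

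$$D(r):=\iint_{|\xi-\eta|<r}\big(G(\xi)G(\eta)-\Omega(\xi)\Omega(\eta)\big)\ge0 .$$

**Lower bound on the energy.** Let

$$\mathcal I=2\pi\mathcal E=\iint\log\frac{|x-\bar y|}{|x-y|}\,\varrho(x)\varrho(y).$$

By (8.1), $\mathcal I'=-4\pi\nu\|\varrho\|_{L^2}^2\ge-1/(2t)$. So $\mathcal I+\log\varepsilon$ is nondecreasing. By (2.2) and (6.1), its limit as $t\to0$ is $\log2-c_G$. Hence

$$\mathcal I\ge\iint\log\frac2{|x-y|}\,G_\varepsilon(x)G_\varepsilon(y).\tag{8.2}$$

**Upper bound on the energy.** Put $r=|x-y|$ and $a=(x_1+y_1)/2$. Then $|x-\bar y|^2\le r^2+4a^2$. Define

$$k(r)=\sup_{b\ge0}\Big[\tfrac12\log(1+4b^2/r^2)-b\Big],\qquad\mathsf d=k(r)+a-\tfrac12\log(1+4a^2/r^2)\ge0 .$$

The function $k$ is nonincreasing and vanishes for $r\ge1$. For small $r$ the supremum is attained at $b=(1+\sqrt{1-r^2})/2$, where

$$k(r)=\log(2/r)+\tfrac12\log b-b .$$

So for $r\le r_0$ we have $k(r)=\log(2/r)-1+O(r^2)$ and $-k'(r)\ge1/(2r)$. Moreover $k(r)\le\log(2/r)-1+Cr^2$ for all $r$.

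Since $\iint a\,\varrho\varrho=\int\varrho\le1$, we have $\mathcal I\le1+\iint(k-\mathsf d)\,\varrho\varrho$. Compare this with (8.2), and write $k$ as a superposition of indicators of disks. The result is

$$\int_0^{r_0/\varepsilon}D(r)\,\frac{dr}r+\iint\mathsf d\;\varrho(x)\varrho(y)\le C\varepsilon^2.\tag{8.3}$$

**The shape.** Let $A=4\sqrt{\log(1/\varepsilon)}$, so that $\iint_{|\xi-\eta|\ge A}GG=\varepsilon^2$. By (8.3), $D(r)\le C\varepsilon^2$ for some $r\in[A,2A]$. Therefore some disk $B$ of radius $2A$ has $m:=\int_B\Omega\ge1-C\varepsilon^2$. Next,

$$\iint(16A^2-|\xi-\eta|^2)_+\,\Omega\Omega\ge16A^2-8-\int_0^{4A}2rD(r)\,dr\ge16A^2-8-CA^2\varepsilon^2 .$$

The left side is at most $16A^2-\iint_{B\times B}|\xi-\eta|^2\,\Omega\Omega$. So the probability density $\hat\Omega=\Omega\mathbf 1_B/m$, with mean $\xi_*\in B$, satisfies

$$\int|\xi-\xi_*|^2\,\hat\Omega\le4+CA^2\varepsilon^2 .$$

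Apply the rescaled form of (8.1) with $\Phi(y)=y\log_+(y/\varepsilon^2)$. Since $\int G\log_+(\varepsilon^2/G)=4\pi\varepsilon^2$,

$$\int_B\Omega\log\Omega\le\int\Phi(G)+m\log\varepsilon^2\le\int G\log G+CA^2\varepsilon^2 .$$

The relative entropy of $\hat\Omega$ with respect to $G(\cdot-\xi_*)$ is thus at most $CA^2\varepsilon^2$. Pinsker's inequality gives the $L^1$ estimate of the theorem, with $q=\varepsilon\xi_*$.

**The position.** By (8.3), some pair $x,y\in\varepsilon B$ in the right half-plane has $\mathsf d\le C\varepsilon^2$. For this pair, $r\le4A\varepsilon$ and $|a-q_1|\le4A\varepsilon$. Also

$$\mathsf d=a-1-\tfrac12\log(a^2+r^2/4)+O(r^2).$$

This forces $a$ to be close to $1$, and then $a-1-\log a\le CA^2\varepsilon^2$. Hence $|q_1-1|\le CA\varepsilon$. ∎
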